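\documentclass[a4paper,10pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\ii}{\mathrm i}
\newcommand{\e}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\bF}{\mathbf F}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bR}{\mathbf R}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
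\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}

\title{\bf Almost periodicity in time for the Boussinesq and
Degasperis--Procesi equations with quasi-periodic data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the good Boussinesq equation
\[
u_{tt}-u_{xx}+u_{xxxx}+(u^2)_{xx}=0,\qquad x\in\R,
\]
with smooth initial data which are quasi-periodic in $x$, with a Diophantine
frequency vector. We prove that, if the data are small in one fixed $C^s$ norm,
then the solution is global, stays quasi-periodic in $x$ with uniform bounds in
every $C^s$ norm, and is almost periodic in time. We obtain the same result for
the Degasperis--Procesi equation near a nonzero constant. This answers, for small
quasi-periodic data, the analogue of Deift's question for two equations whose Lax
operator has order three and is not self-adjoint. The proof has two parts. First
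we identify the spectral curve with a plane cut along a rapidly shrinking family
of segments. Then we construct an Abel map on this domain and show that it
straightens the flows in space and in time.
\end{abstract}

\tableofcontents

\section{Introduction}

Solutions of an integrable PDE on the circle are expected to move linearly on a
torus, and hence to be almost periodic in time. For KdV this is a theorem of
McKean and Trubowitz \cite{MT}. Deift \cite{De} asked whether the same is true on
the line when the initial datum is almost periodic. In full generality the answer
is negative, see \cite{CKV}, \cite{Zh}. The basic case in which one expects a
positive answer is that of small quasi-periodic data with Diophantine frequencies.
Even there global existence is an issue, because the usual conservation laws only
control averages of derivatives in the $x$ direction.

For KdV with small analytic data, global existence was proved by Damanik and
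Goldstein \cite{DG}, and almost periodicity by Binder, Damanik, Goldstein and
Luki\'c \cite{BDGL}. Results of this type are now known for the KdV hierarchy
\cite{EVY}, the Toda lattice \cite{LYZZ}, the defocusing NLS equation \cite{FLLZ}
and the defocusing mKdV equation \cite{LL}. In all these cases the Lax operator is
self-adjoint and the spectral curve has two sheets. One can then use the inverse
theory of reflectionless operators, in the form given by Sodin and Yuditskii
\cite{SY} or through the Dubrovin equations.

In this paper we treat two classical equations which fall outside this theory. The
first is the \textbf{good Boussinesq equation}, which we write as the system
\begin{equation}\label{Bsq}
u_t=v_x,\qquad v_t=(u-u_{xx}-u^2)_x .
\end{equation}
Its Lax pair goes back to Zakharov \cite{Za}. Small periodic data were studied by
McKean \cite{McK}; see also Badanin and Korotyaev \cite{BK}. For quasi-periodic
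data, Gao, Li and Su \cite{GLS} proved local existence and uniqueness, and pointed
out that the globalization argument of \cite{DG} is not available. For other local
results with such data we refer to \cite{Pa}, \cite{WWZ}. The second is the
\textbf{Degasperis--Procesi (DP) equation} \cite{DP}
\begin{equation}\label{DP}
M_t+UM_x+3U_xM=0,\qquad M:=U-U_{xx},
\end{equation}
whose Lax pair was found in \cite{DHH}. As far as we know, for either equation
almost periodicity in time was not known for any open set of quasi-periodic data
with two or more frequencies.

\medskip

Let $\nu\ge1$, $\tau\ge1$, $\gamma\in(0,1)$ and $\T:=\R/2\pi\Z$. We consider
$\omega\in\R^\nu$ such that
\begin{equation}\label{dioph}
|\omega|\le\gamma^{-1},\qquad |\omega\cdot k|\ge\gamma|k|^{-\tau}
\quad\forall\,k\in\Z^\nu\setminus\{0\}.
\end{equation}
A quasi-periodic function of $x$ is the restriction of a function on $\T^\nu$ to a
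line $x\mapsto\theta+\omega x$. Accordingly we regard \eqref{Bsq} and \eqref{DP}
as equations on $\T^\nu$, with $\partial_x=\omega\cdot\partial_\theta$. We denote
by $\|\cdot\|_s$ the norm of $C^s(\T^\nu)$. A map $u\colon\R\to C^\infty(\T^\nu)$
is called \emph{almost periodic} if $u(t)=\mathcal U(\Omega t)$, where $\cJ$ is an
at most countable set, $\Omega\in\R^\cJ$, and
$\mathcal U\colon\T^\cJ\to C^\infty(\T^\nu)$ is continuous for the product
topology.

\begin{mainthm}\label{thmB}
There exist $s=s(\nu,\tau)$ and $\e=\e(\nu,\tau,\gamma)>0$ with the following
property. Let $\omega$ satisfy \eqref{dioph} and let
$u_0,v_0\in C^\infty(\T^\nu,\R)$ satisfy $\|u_0\|_s+\|v_0\|_s\le\e$. Then
\eqref{Bsq} has a unique solution $(u,v)\in C^\infty(\T^\nu\times\R,\R^2)$ with
datum $(u_0,v_0)$, and this solution is almost periodic in time.
\end{mainthm}

\begin{mainthm}\label{thmDP}
There exist $s=s(\nu,\tau)$ and $\e=\e(\nu,\tau,\gamma)>0$ with the following
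property. Let $\omega$ satisfy \eqref{dioph} and let $U_0\in C^\infty(\T^\nu,\R)$
satisfy $\|U_0-1\|_s\le\e$. Then \eqref{DP} has a unique solution
$U\in C^\infty(\T^\nu\times\R,\R)$ with datum $U_0$, and this solution is almost
periodic in time.
\end{mainthm}

Since $\T^\cJ$ is compact, we have the following consequence.

\begin{maincor}
The orbits of the solutions in Theorems \ref{thmB} and \ref{thmDP} are relatively
compact in $C^\infty(\T^\nu)$. In particular all their Sobolev norms are bounded
for $t\in\R$. The corresponding solutions on the line are Bohr almost periodic
functions of $(x,t)\in\R^2$.
\end{maincor}

Both theorems follow from a result on isospectral deformations of third order
operators. To state it we need some definitions.

\paragraph{Third order operators.}
We write $\partial:=\omega\cdot\partial_\theta$ and $h':=\partial h$, and we denote
by $\av h$ the average of $h$ on $\T^\nu$. For $a,b\in C^\infty(\T^\nu,\R)$ we set
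\[
L=\partial^3+a\,\partial+b,\qquad \|L\|_s:=\|a+3\|_s+\|b\|_s,\qquad
|L|:=\|L\|_0+\|a'\|_0 .
\]
We say that $L$ is \emph{admissible} if $|L|<\delta_0$, where $\delta_0>0$ is a
small absolute constant.

\paragraph{Floquet solutions.}
A \emph{Floquet solution} at $\lambda\in\C$ is a function $m$ on $\T^\nu$,
continuous together with $m'$ and $m''$, such that
\begin{equation}\label{ricc}
m''+3mm'+m^3+am+b=\lambda .
\end{equation}
Equivalently, $\psi=\exp\int m\,dx$ solves $L\psi=\lambda\psi$ on each line
$\theta+\omega x$. The number $\av m$ is its \emph{exponent}. We show in Section
\ref{sec:fact} that, if $L$ is admissible and $\lambda$ is non-real or close to
$0$, there are exactly three Floquet solutions $m_1,m_2,m_3$. They are holomorphic
in $\lambda$, and we label them so that their exponents satisfy
$\Re p_1>\Re p_2>\Re p_3$. We denote by $\psi_l$ the solution associated to $m_l$.

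\begin{defi}[{\bf Lax family}]\label{def:lax}
Let $\cI\ni0$ be an open interval. A family $L(t)$, $t\in\cI$, of admissible
operators with coefficients smooth in $(\theta,t)$ is a Lax family if there is an
operator
\[
B=c\,\partial^2+B_1+\lambda^{-1}B_0
\]
with the two properties below. Here $c\in\R$, $B_1$ is a function, $B_0$ is a
differential operator of order at most two in $\partial$, and all coefficients are
real, smooth in $(\theta,t)$ and independent of $\lambda$.
\begin{itemize}
\item[(i)] For $\lambda\ne0$ the equations $L\psi=\lambda\psi$ and $\psi_t=B\psi$
are compatible.
\item[(ii)] At $\lambda=0$ one has $B_0\psi_l=e_l\psi_l$ for $l=1,2,3$, with real
constants $e_l$.
\end{itemize}
We set $\beta_l:=B\psi_l/\psi_l$ and
$\beta_l^0:=\lim_{\lambda\to0}(\beta_l-e_l/\lambda)$. These are functions of
$(\theta,t)$.
\end{defi}

\paragraph{Notation.}
We denote by $C$ positive constants which may change from line to line and may
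depend on $\nu,\tau,\gamma$. A dot denotes the derivative with respect to a
spectral parameter.

\begin{thm}[{\bf Linearization}]\label{thm:lin}
For every integer $r\ge1$ and every $\delta>0$ there exist $s=s(r,\nu,\tau)$ and
$\e=\e(r,\delta,\nu,\tau,\gamma)>0$ such that the following holds. Let $L(t)$,
$t\in\cI$, be a Lax family with $\|L(0)\|_s\le\e$. Then:

\smallskip\noindent
$(i)$ there are an at most countable set $\cJ$, a vector $\Omega\in\R^\cJ$, real
constants $q_1,q_3,E$ and continuous maps
$\cT_1,\cT_3\colon\T^\cJ\to C^\infty(\T^\nu,\R)$, with
$\|\cT_l(\alpha)\|_r\le\delta$ for all $\alpha$, such that
\begin{equation}\label{trace}
m_l\big|_{\lambda=0}=q_l+\partial\,\cT_l(\Omega t)\quad(l=1,3),\qquad
\beta_1^0-\beta_3^0=E+\partial_t\big[(\cT_1-\cT_3)(\Omega t)\big];
\end{equation}

\noindent
$(ii)$ $\|L(t)\|_r\le\delta$ for all $t\in\cI$, and $t\mapsto(a,b)$ is the
restriction to $\cI$ of an almost periodic map.
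\end{thm}

We add some comments on these statements.
\begin{itemize}
\item Smallness is required in one fixed norm, while the conclusions hold in all
norms. The data need not be analytic, and \eqref{dioph} is the only non-resonance
condition.
\item Some restriction on the data is necessary in Theorem \ref{thmB}, since
\eqref{Bsq} has solutions which blow up \cite{KL}. Writing the equation as a
system only means that $u_t(0)$ has zero average. Without this condition $\av u$
grows linearly.
\item By the symmetry $U\mapsto cU(x,ct)$, the constant $1$ in Theorem \ref{thmDP}
may be replaced by any nonzero constant.
\end{itemize}

\subsection{Strategy of the proof}

\paragraph{Step one.}
We study the three-sheeted surface $\cC:=\{1,2,3\}\times(\C\setminus\R)$ and the
map
\[
p\colon\cC\to\C,\qquad p(l,\lambda):=p_l(\lambda).
\]
On each half-plane $\pm\Re\lambda\ge0$ one Floquet solution is well separated from
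the other two. Factoring it out leaves a Schr\"odinger equation whose potential
depends on the energy. In the periodic case this reduction is due to McKean
\cite{McK}, see also \cite{BK}. The gaps of the two resulting equations are
labelled by a set $\cJ$ of pairs $j=(\sigma,k_j)$, where $\sigma=\pm1$,
$k_j\in\Z^\nu$ and $\omega\cdot k_j>0$. We write $|j|:=|k_j|$. Over each gap lies
a closed curve $O_j$ in the boundary of $\cC$, which we call an \emph{oval} (see
Section \ref{sec:gaps}).

Since $\cC$ has no hyperelliptic involution, we cannot work on a single sheet. We
use $p$ as a global coordinate instead, as Marchenko and Ostrovskii \cite{MO} and
Krichever \cite{Kr} did for periodic operators.

\begin{thm}[{\bf Spectral curve}]\label{thm:curve}
For every $r\ge0$ and $\delta>0$ there exist $s=s(r,\nu,\tau)$ and $\e>0$ such
that, if $\|L\|_s\le\e$, the following holds.

\smallskip\noindent
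$(i)$ The map $p$ is injective on $\cC$ and its image has full measure in $\C$.

\smallskip\noindent
$(ii)$ It identifies each oval $O_j$ with the two sides of a segment $S_j$ of the
line $\Im p=\omega\cdot k_j/2$.

\smallskip\noindent
$(iii)$ The sums $\Gamma_{r'}:=\sum_{j\in\cJ}|S_j|\,|j|^{r'}$ are finite for every
$r'$, and $\Gamma_r\le\delta$.

\smallskip\noindent
$(iv)$ Two distinct segments of the family $\{S_j,\overline{S_j}\}_{j\in\cJ}$,
with indices $i$ and $j$, are at distance at least $C^{-1}(|i||j|)^{-\tau}$. Here
the bar denotes complex conjugation. The three real points $q_l:=p_l(0)$ satisfy
$\dist(q_l,S_j)\ge C^{-1}$, and $\dist(p,S_j)\ge C^{-1}p$ for real $p\ge2$.
\end{thm}

The segments can accumulate on the whole of the curves along which the sheets are
glued, so there is in general no analytic continuation from one sheet to another.
We prove that Cauchy's formula holds nevertheless, with contributions from the
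segments only (Proposition \ref{prop:cauchy}). The bound on $|S_j|$ comes from a
KAM reduction to constant coefficients, which is given in Appendix \ref{app}.

\paragraph{Step two.}
For each $(\theta,t)$ the solution $\psi$ changes sign once along each oval. The
positions of these sign changes form the \emph{divisor} $\phi(\theta,t)\in\T^\cJ$.
It determines the imaginary part of $\log\psi$ on the segments, and we recover
$\log\psi$ by solving a Dirichlet problem. The solvability conditions of this
problem define an Abel map. This is in the spirit of the construction by harmonic
measures in \cite{SY}. For $\theta\in\T^\nu$ we write
$\mathbf k\theta:=(k_j\cdot\theta)_{j\in\cJ}$.

\begin{thm}[{\bf Abel map}]\label{thm:abel}
Let $L$ be as in Theorem \ref{thm:curve}, with $\Gamma_{2\tau}$ small enough in
terms of $\nu,\tau,\gamma$. There are a homeomorphism $\cA$ of $\T^\cJ$ and
continuous functions $T_1,T_3\colon\T^\cJ\to\R$ with the following properties.

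\smallskip\noindent
$(i)$ For every $\alpha\in\T^\cJ$ and every integer $r\ge1$,
\begin{equation}\label{Tsmooth}
\big\|\theta\mapsto T_l(\cA^{-1}(\alpha+\mathbf k\theta))\big\|_r\le
K_r\,\Gamma_{(r+1)\tau},
\end{equation}
where $K_r$ depends only on $r,\nu,\tau,\gamma$ and on an upper bound for
$\Gamma_{(r+1)\tau}$.

\smallskip\noindent
$(ii)$ For every Lax family with $L(0)=L$ there are a continuous map
$\phi\colon\T^\nu\times\cI\to\T^\cJ$ and constants $\alpha^0\in\T^\cJ$,
$\Omega\in\R^\cJ$, $E\in\R$ such that
\begin{gather}
\cA(\phi(\theta,t))=\alpha^0+\mathbf k\theta+\Omega t,\label{linear}\\
m_l\big|_{\lambda=0}=q_l+\partial\,T_l(\phi),\qquad
\beta_1^0-\beta_3^0=E+\partial_t\big[T_1(\phi)-T_3(\phi)\big].\label{trace2}
\end{gather}
\end{thm}

By \eqref{linear}, all translations of $\T^\nu$ act linearly, and not only those
along $\omega$. This is the source of the bounds on the derivatives transversal to
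$\omega$, which are uniform in time. Global existence then follows from the local
theory by a continuity argument, see Section \ref{sec:concl}.

\section{Functional setting}\label{sec:setting}

In this section we collect the facts that we need on the equation
\begin{equation}\label{schr}
y''=Q(\theta+\omega x)\,y,\qquad Q\in C(\T^\nu,\C),
\end{equation}
and on the Riccati equation $n'+n^2=Q$ for $n=y'/y$.

\paragraph{Lyapunov exponent.}
The Lyapunov exponent $\ell(Q)\ge0$ is upper semicontinuous in $Q$. For every
$\kappa\in\C$,
\begin{equation}\label{LEbound}
\ell(Q)\le|\Im\kappa|+2\|Q+\kappa^2\|_0^{1/2}.
\end{equation}
If $|\kappa|^2\ge\|Q+\kappa^2\|_0$, this follows from the equations for
$y'\pm\ii\kappa y$. Otherwise it follows from $\ell(Q)\le\|Q\|_0^{1/2}$.

We call $Q$ \emph{hyperbolic} if \eqref{schr} has an exponential dichotomy. This
is an open condition. For such $Q$ let $n_\pm(\theta)\in\C\cup\{\infty\}$ be the
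values of $y'/y$ at $x=0$ for the solutions $y_\pm$ which decay at $\pm\infty$.
They are continuous in $(\theta,Q)$ and holomorphic in $Q$, and $\ell$ is harmonic
along holomorphic families of hyperbolic potentials.

\paragraph{Real potentials.}
For real $Q$ let $\vartheta=\arg(y'+\ii y)$ be the Pr\"ufer angle, so that
$n=\cot\vartheta$. We use the following results of Johnson and Moser \cite{JM} and
Johnson \cite{Jo}. The limit $\rho(Q)=\lim(\vartheta(x)-\vartheta(0))/x$ exists,
uniformly in $\theta$ and in the solution. It is continuous and non-increasing in
$Q$. The potential $Q$ is hyperbolic if and only if $e\mapsto\rho(Q-e)$ is
constant near $e=0$, and in this case $2\rho(Q)\in\omega\cdot\Z^\nu$.

Let $Q$ be real and hyperbolic. If $\rho(Q)=0$ then $n_\pm$ are finite, since
otherwise $y_\pm$ would vanish with positive frequency. Under a variation $\dot Q$
the angles $\vartheta_\pm$ of $y_\pm$ vary by
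\begin{equation}\label{mono}
\dot\vartheta_-=-\frac{\int_{-\infty}^0\dot Q\,y_-^2\,dx}{y_-(0)^2+y_-'(0)^2},
\qquad
\dot\vartheta_+=\frac{\int_0^{\infty}\dot Q\,y_+^2\,dx}{y_+(0)^2+y_+'(0)^2}.
\end{equation}

\paragraph{Dissipative potentials.}
If $\Im Q<0$ on $\T^\nu$, then by Weyl's theory $Q$ is hyperbolic, $n_\pm$ are
finite and $h_\pm:=\pm\Im n_\pm>0$. Set $W(Q):=\av{n_+}$. Averaging the
derivatives of $\log(n_+-n_-)$, of $\log h_\pm$ and of $\log(n_++\ii\kappa)$ we
obtain
\begin{gather}
\av{n_-}=-W,\qquad 2\ell=-2\Re W=\av{-\Im Q/h_\pm},\label{Wid}\\
|W-\ii\kappa|=\Big|\Big\langle\frac{Q+\kappa^2}{n_++\ii\kappa}\Big\rangle\Big|
\le\frac{\|Q+\kappa^2\|_0}{\Re\kappa}\qquad\text{if }\Re\kappa>0.\label{Wbound}
\end{gather}

\begin{lem}\label{lem:rot}
If $\Im Q<0$ and $Q$ tends uniformly to a real potential $Q_0$, then
$\Im W(Q)\to\rho(Q_0)$.
\end{lem}

\begin{proof}
Let $\Im Q\le0$ and $X>0$. If $n(X)$ lies in the closed upper half-plane
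(including $\infty$), then so does $n(x)$ for $x\le X$. The increment of
$\arg(y'+\ii y)$ on $[0,X]$ is then $\Im\int_0^X(Q+\ii n)/(n+\ii)\,dx$. It is
continuous in $(\theta,n(X),Q)$ and harmonic in $n(X)$. For $Q=Q_0$ it equals
$\rho(Q_0)X+o(X)$ uniformly for real $n(X)$, hence for all $n(X)$ by the maximum
principle. For $\Im Q<0$ and $n=n_+$, its average in $\theta$ is $X\Im W(Q)$. Now
let first $Q\to Q_0$ and then $X\to\infty$.
\end{proof}

\begin{lem}\label{lem:tail}
Let $n\colon\T^\nu\to\C\cup\{\infty\}$ be a continuous solution of $n'+n^2=Q$.
Then the set $\{|n|>R\}$ has measure at most $C(1+\|Q\|_0)^{1/2}/R$.
\end{lem}

\begin{proof}
Let $K:=(1+\|Q\|_0)^{1/2}$ and $R\ge4K$. The function $w=1/n$ satisfies
$|w'-1|\le1/4$ where $|w|\le1/(2K)$. On a line, consider a component of
$\{|w|<1/(2K)\}$ which meets $\{|w|<1/R\}$. Its length is at least $1/(5K)$, and
its intersection with the second set has length at most $3/R$. The ergodic theorem
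gives the claim.
\end{proof}

The next lemma is Kotani's argument \cite{Ko}, adapted to a nonlinear dependence
on the energy.

\begin{lem}\label{lem:kotani}
Let $Q(z)$ be holomorphic near $z_0\in\R$, real for real $z$, with
$\dot Q(z_0)<0$ on $\T^\nu$. Assume that $\ell(Q(z_0))=0$ and that
$\dot W(z_0+\ii\eta)$ has a finite limit as $\eta\downarrow0$. Then
$(n_+-\overline{n_-})(z_0+\ii\eta)\to0$ in measure on $\T^\nu$.
\end{lem}

\begin{proof}
By upper semicontinuity $\ell(z_0+\ii\eta)\to0$. Hence $\ell/\eta$ and
$\partial_\eta\ell=\Im\dot W$ have the same finite limit. Put $r:=-\dot Q(z_0)$.
By \eqref{Wid}, the averages $\av{1/h_\pm}$ stay bounded and
$\av{r/h_\pm}=2\ell/\eta+o(1)$.

The function $G:=(n_--n_+)^{-1}$ satisfies $G'=(n_++n_-)G$ and $|G|\le1/h_+$.
Multiplying $\dot n_-'+2n_-\dot n_-=\dot Q$ by $G$ and averaging, we get
$\dot W=-\av{G\dot Q}$. Thus $\partial_\eta\ell=\av{r\Im G}+o(1)$. Since
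$\Im G=(h_++h_-)|G|^2$,
\[
\Big\langle r\Big(\frac1{h_+}+\frac1{h_-}\Big)
\frac{|n_+-\overline{n_-}|^2}{|n_+-n_-|^2}\Big\rangle
=\Big\langle r\Big(\frac1{h_+}+\frac1{h_-}-4\Im G\Big)\Big\rangle
=4\frac{\ell}{\eta}-4\partial_\eta\ell+o(1)\to0 .
\]
Where $|n_\pm|\le R$, the integrand on the left is at least
$r|n_+-\overline{n_-}|^2/(4R^3)$. We conclude by Lemma \ref{lem:tail}.
\end{proof}

\section{The spectral curve}

This section contains the proof of Theorem \ref{thm:curve}.

\subsection{Factorization}\label{sec:fact}

Here we only assume that $L$ is admissible. Define
\[
Z:=\{\cosh(\xi_1+\ii\xi_2):\ \xi_1\in\R,\ |\xi_2|<\pi/4\}
=\{z:\ \Re z>0,\ \Re z^2>1/2\}.
\]
Let $Z'$ be the larger domain given by $|\xi_2|<3\pi/10$, so that
$\dist(Z,\C\setminus Z')>0$. If $\kappa^2=3(z^2-1)$, then
$|\Im\kappa|=\sqrt3\,|\tan\xi_2|\Re z$. Hence
\begin{equation}\label{kappa}
|\Im\kappa|\le\sqrt3\,\Re z\quad\text{on }Z,\qquad
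|\Im\kappa|\le\tfrac52\Re z\quad\text{on }Z'.
\end{equation}
For $\sigma=\pm1$ we use the \emph{chart}
\[
\lambda=\sigma(6z-8z^3)=-2\sigma\cosh3(\xi_1+\ii\xi_2),\qquad z\in Z .
\]
It is injective, it covers the half-plane $\sigma\Re\lambda\le0$, and $\lambda$ is
real exactly when $z$ is real. The value $\lambda=0$ corresponds to $z=\sqrt3/2$.

\begin{lem}\label{lem:pert}
Let $w\in\pm2Z'$, and let $a,b$ be complex continuous functions with
$\|a+3\|_0+\|b\|_0$ less than a small absolute constant. Then \eqref{ricc} with
$\lambda=w^3-3w$ has a solution $m=w+h$ with
\[
|w|\,\|h\|_0+\|h'\|_0\le C(\|a+3\|_0+\|b\|_0),
\]
where $C$ is absolute. This solution is holomorphic in $(w,a,b)$, it is real for
real data, and its dependence on $(a,b)$ commutes with the translations of
$\T^\nu$.
\end{lem}

\begin{proof}
The equation for $h$ is
\[
h''+3wh'+(3w^2-3)h=-3hh'-3wh^2-h^3-(a+3)(w+h)-b .
\]
For $w=\pm2z$ the characteristic roots of the left side are $\mp3z+\ii\kappa$ and
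$\mp3z-\ii\kappa$. By \eqref{kappa}, their moduli and the moduli of their real
parts are comparable to $|w|\ge1$. Hence the left side has an inverse on
$C(\T^\nu)$, given by convolution along the lines. Its norm, with values in the
space normed by $|w|\|h\|_0+\|h'\|_0$, is at most $C/|w|$. The lemma follows from
the contraction principle.
\end{proof}

Fix a chart. Let $m_0$ be the solution given by Lemma \ref{lem:pert} for
$w=-2\sigma z$. Let $2f$ be the solution given by the same lemma for $w=2\sigma z$,
with $b$ replaced by $a'-b$. Thus
\[
2f''+12ff'+8f^3+2af+a'-b=-\lambda,
\]
and this is equivalent to
\begin{equation}\label{factor}
L-\lambda=(\partial+2f)\circ\big((\partial-f)^2-Q\big),\qquad Q:=-3f^2-3f'-a .
\end{equation}
We write $Q=V-3(z^2-1)$. By Lemma \ref{lem:pert}, $\|V\|_0$ and
$|z|\,\|f-\sigma z\|_0$ are $O(|L|)$ uniformly in $Z'$. Cauchy's estimates in $z$
give, for $z\in Z$,
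\begin{equation}\label{Qmono}
|\dot f|\le2,\qquad \dot Q\le-5z\ \text{ if } z\in\R,\qquad
\Im Q\le-5\Re z\,\Im z\ \text{ if }\Im z>0 .
\end{equation}
Moreover $V$ is a bounded holomorphic function of $(a,a'-b)\in C(\T^\nu)^2$ which
commutes with translations. Cauchy's estimates and the chain rule give
\begin{equation}\label{Vs}
\sup_{z\in Z}\|V\|_s<\infty\ \text{ for all } s,\qquad
\sup_{z\in Z}\|V\|_s\le C_s\|L\|_{s+1}\ \text{ if }\|L\|_{s+1}\le1 .
\end{equation}
In the same way, if $L$ depends smoothly on $t$, all derivatives of $f$ and $V$ in
$(\theta,t)$ are bounded uniformly in $z$, locally uniformly in $t$.

For non-real $z$ the potential $Q(z)$ is hyperbolic, and
$n_\pm(\bar z)=\overline{n_\pm(z)}$. By \eqref{factor} we have three Floquet
solutions, which we call \emph{branches}:
\[
m_0,\qquad f+n_+,\qquad f+n_- .
\]
The real parts of their exponents are $-2\sigma\Re z+O(\delta_0)$ and
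$\Re\av f\mp\ell$. They are distinct, because
$0<\ell\le\sqrt3\Re z+O(\delta_0^{1/2})$ by \eqref{LEbound} and \eqref{kappa}. A
combination of two or more of the corresponding solutions $\psi$ has different
exponential rates at $+\infty$ and at $-\infty$. Hence there is no other Floquet
solution, and the two charts agree where they overlap. This defines $m_l$ and
$p_l$ on $\C\setminus\R$.

Apply \eqref{Wbound} with $\kappa=1$ for bounded $z$, and with
$\kappa^2=3(z^2-1)$ for large $z$. It shows that $p_l$ is bounded on bounded sets
and that, as $\lambda\to\infty$,
\begin{equation}\label{asym}
p_l(\lambda)=w_l+O(|\lambda|^{-1/3}),\qquad
\text{where } w_1,w_2,w_3 \text{ are the roots of } w^3-3w=\lambda .
\end{equation}

For real $z\in Z$ the rotation number $\rho(z)$ is continuous and non-decreasing.
By \eqref{Qmono} and Section \ref{sec:setting}, $Q(z)$ is hyperbolic exactly when
$\rho$ is constant near $z$. Thus the hyperbolic set is the union of the open
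intervals
\[
I_0:=\operatorname{int}\{\rho=0\},\qquad
I_j:=\operatorname{int}\{2\rho=\omega\cdot k\},\quad j=(\sigma,k),\quad
\omega\cdot k>0 .
\]
We let $\cJ$ be the set of $j$ for which $I_j\neq\emptyset$, and we call these
intervals \emph{gaps}. The branch $m_0$ is holomorphic on all of $Z$, and the
branches $f+n_\pm$ extend holomorphically across $I_0$. Since
$Q(\sqrt3/2)=3/4+O(\delta_0)>0$, all three are holomorphic near $\lambda=0$. By
Lemma \ref{lem:pert},
\begin{equation}\label{q}
q_1=\sqrt3+O(|L|),\qquad q_3=-\sqrt3+O(|L|),\qquad q_2=O(|L|),
\end{equation}
where the last estimate follows from $q_1+q_2=2\av f$ in the chart $\sigma=1$.

\subsection{Gaps and ovals}\label{sec:gaps}

Let now $\|L\|_s\le\e$. By \eqref{Vs} we can apply Proposition \ref{prop:kam} to
$Q(z)$ for every real $z\in Z$. We find that $\ell(z)=0$ outside the hyperbolic
set, and that $\ell_j:=\sup_{I_j}\ell$ satisfies
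\begin{equation}\label{ellj}
\ell_j\le\delta'|j|^{-r-\nu-1},\qquad \ell_j=O(|j|^{-r'})\ \text{ for every } r' .
\end{equation}
Here $s$ depends only on $r,\nu,\tau$, and $\delta'>0$ is as small as we wish if
$\e$ is small.

By Sturm comparison, $|\rho^2-3(z^2-1)|\le\|V\|_0$ on $I_j$. Hence
$|I_j|=O(\delta_0)$, and $1-O(\delta_0)\le z\le C|j|$ on $I_j$. The disc with
diameter $I_j$ therefore lies in $Z$, and $\ell$ is positive and harmonic on it.
For $\Im z>0$, \eqref{Wid}, \eqref{Qmono} and Jensen's inequality give
\[
2\ell\ge\frac{5\Re z\,\Im z}{\av{h_+}}\ge C^{-1}\Im z,
\]
because $\av{h_+}=\Im W\le C|z|$. Harnack's inequality now yields
\begin{equation}\label{gaplength}
|I_j|\le C\ell_j .
\end{equation}

\begin{lem}\label{lem:H1}
The function $W$ extends continuously from $Z\cap\{\Im z>0\}$ to $Z\cap\R$. Its
boundary value is $-\ell+\ii\rho$ and is locally absolutely continuous. As
$\eta\downarrow0$, $\dot W(\cdot+\ii\eta)$ converges to the derivative of the
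boundary value almost everywhere and in $L^1_{\rm loc}$. Finally $|\dot W|^2$ is
locally integrable up to the real axis.
\end{lem}

\begin{proof}
The function $W$ is locally bounded. At each real point it tends to
$-\ell+\ii\rho$. For the imaginary part this is Lemma \ref{lem:rot}. For the real
part it follows from the continuity of $\ell$ at hyperbolic points, and from upper
semicontinuity at the other points, where $\ell=0$.

Let $[z_1,z_2]\subset Z\cap\R$. The imaginary part of
\[
W(z)+\frac1\pi\int_{z_1}^{z_2}\log(z-z')\,d\rho(z')
\]
tends to the constant $\rho(z_2)$ on $(z_1,z_2)$, so this function extends
holomorphically across $(z_1,z_2)$. This has two consequences. First, $\dot W$ is
locally the Cauchy transform of a measure plus a holomorphic function, so it has
finite vertical limits almost everywhere. Second, on a compact subinterval of
$(z_1,z_2)$, the restriction of $\ell$ to $I_0$ and to each gap is a concave
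function plus one fixed Lipschitz function. The variation of $\ell$ on the closure
of $I_j$ is thus $O(\ell_j+|I_j|)$. By \eqref{ellj} and \eqref{gaplength},
$-\ell+\ii\rho$ has locally bounded variation.

Consider a thin rectangle above the real axis, whose two real vertices are points
where $\dot W$ has a finite vertical limit. The boundary function of $W$ on this
rectangle has bounded variation. By the theorem of F.\ and M.\ Riesz, a bounded
holomorphic function on the disc whose boundary function has bounded variation is
continuous on the closed disc, is absolutely continuous on the circle, and has
derivative in $H^1$ (see \cite[Theorems 3.10 and 3.11]{Du}). Transferred to the
rectangle, this gives the first three statements. The last one follows from
Green's formula applied to $\overline W\,dW$.
\end{proof}

We denote by $n$ the one of $n_\pm$ which has positive imaginary part:
\[
n(z):=n_+(z)\ \text{ for }\Im z>0,\qquad n(z):=n_-(z)\ \text{ for }\Im z<0 .
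\]
On the branch $f+n$ the exponent has the boundary values
\begin{equation}\label{pboundary}
p(z\pm\ii0)=\av f\mp\ell+\ii\rho .
\end{equation}
The \emph{oval} $O_j$ is the closed curve formed by the two edges $I_j\pm\ii0$ of
this branch, joined at their endpoints. We orient it as part of the boundary of
$\cC$. Since $\ell=0$ at the endpoints, $p$ is continuous on $O_j$. Its image
$S_j$ is a segment of positive length on the line $\Im p=\omega\cdot k_j/2$.
Complex conjugation gives a second oval $\overline{O_j}$, with image
$\overline{S_j}$.

\subsection{Proof of Theorem \ref{thm:curve} and a Cauchy formula}

\begin{defi}\label{def:reg}
A holomorphic function $F$ on $\cC$ is \emph{regular} if:
\begin{itemize}
\item[(a)] $|F|$ is bounded by a polynomial in $|\lambda|$, and
$F(l,\bar\lambda)=\overline{F(l,\lambda)}$;
\item[(b)] in each chart, $F$ extends holomorphically across $Z\cap\R$ on the
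branch $m_0$, and across $I_0$ on the branches $f+n_\pm$;
\item[(c)] in each chart, on the branch $f+n$, one has $F(z+\ii0)=F(z-\ii0)$ for
almost every real $z$ outside the hyperbolic set.
\end{itemize}
\end{defi}

Let $F$ be regular and $\chi\in C_c^\infty(\C)$. We claim that
\begin{equation}\label{stokes}
\int_\cC\frac{\partial\chi}{\partial\bar p}(p)\,F\,d\bar p\wedge dp
=\sum_{j\in\cJ}\Big(\oint_{O_j}+\oint_{\overline{O_j}}\Big)\chi(p)\,F\,dp .
\end{equation}
By \eqref{asym}, $\chi(p)$ vanishes for large $\lambda$. By Lemma \ref{lem:H1} and
Fatou's theorem we may apply Stokes' formula to $\chi(p)F\,dp$ on each of the six
half-planes of $\cC$. On the intervals in (b) the boundary terms cancel in pairs.
Outside the hyperbolic set the two absolutely continuous functions in
\eqref{pboundary} coincide, so their derivatives coincide almost everywhere on
that set. By (c) the corresponding terms cancel as well, and so do their complex
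conjugates. Only the ovals remain, and \eqref{stokes} follows.

\begin{proof}[{\bf Proof of Theorem \ref{thm:curve}}]
$(i)$ Take $F=1$ in \eqref{stokes}. The right side vanishes, because each oval is
mapped to a closed path contained in a line. Hence the number of preimages under
$p$, which is a locally integrable function, is holomorphic in the sense of
distributions. It is therefore constant almost everywhere. By \eqref{asym}, a
point near a large positive number can only be attained on the branch $m_0$ of the
chart $\sigma=-1$. There $p=2z+O(1/|z|)$, so it is attained once by Rouch\'e's
theorem. The constant is thus $1$. Since $p$ is an open map, it is injective.

$(ii)$ The function $p$ extends holomorphically across each open edge of $O_j$.
Near a point of the edge where $\dot p\ne0$, it maps the adjacent part of $\cC$
onto a one-sided neighbourhood of an interval of $S_j$. This neighbourhood lies on
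the left of the direction of motion. By $(i)$, no interval of $S_j$ is covered
twice in the same direction. Hence $p$ runs through $S_j$ exactly once in each
direction. Moreover, for almost every point of $S_j$, the limits of
$F\circ p^{-1}$ from above and from below are the boundary values of $F$ at the
two corresponding points of $O_j$.

$(iii)$ By \eqref{Qmono}, \eqref{pboundary} and \eqref{gaplength} we have
$|S_j|\le2\ell_j+2|I_j|\le C\ell_j$. Now use \eqref{ellj}.

$(iv)$ By Sturm comparison and \eqref{LEbound}, the points of $S_j$ satisfy
\[
\Re p=\sigma\big(1+(\Im p)^2/3\big)^{1/2}+O(\delta_0^{1/2}).
\]
Together with \eqref{q}, this gives the bounds on the distance from real points.
It also shows that two distinct segments at the same height are at distance at
least $1$. For segments at different heights we use \eqref{dioph}.
\end{proof}

From now on we regard functions on $\cC$ as functions of $p$, and we write
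$G^*(p):=\overline{G(\bar p)}$.

\begin{prop}[{\bf Cauchy formula}]\label{prop:cauchy}
Let $F$ be regular, and let $F_j$ be the Cauchy integral of the jump of $F$ across
$S_j$. There is a real polynomial $P$ such that
\begin{equation}\label{cauchy}
F=P+\sum_{j\in\cJ}(F_j+F_j^*)
\end{equation}
almost everywhere in $\C$. The identity also holds for the boundary values, almost
everywhere on both sides of each segment.
\end{prop}

\begin{proof}
In this proof the constants depend on $F$ and $L$. Since $z\le C|j|$ on $I_j$, the
jump across $S_j$ is bounded by $C|j|^C$. The $L^1$ norm of $F_j$ on any unit disc
is then at most $C|S_j||j|^C$, which is summable. By \eqref{stokes}, the difference
between $F$ and the series is an entire function. It has polynomial growth by (a)
and \eqref{asym}, so it is a polynomial. It is real by symmetry.

On every horizontal line $F_j$ has $L^2$ norm at most $C|S_j|^{1/2}|j|^C$, and it
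has one-sided limits in $L^2$ as the height varies. These bounds are summable, so
we can take boundary values term by term.
\end{proof}

\section{The Abel map}

In this section we prove Theorem \ref{thm:abel}.

\subsection{Construction and inversion}

Let $\zeta_j\colon(\C\cup\{\infty\})\setminus S_j\to\{|\zeta|<1\}$ be the inverse
of $\zeta\mapsto s_j+\frac14|S_j|(\zeta+\zeta^{-1})$, where $s_j$ is the midpoint
of $S_j$. By Theorem \ref{thm:curve}$(ii)$ it identifies $O_j$ with the unit
circle. Comparing the images of $\zeta$ and $\zeta/|\zeta|$ one finds
\begin{equation}\label{zeta}
\frac{|\zeta_j(p)|}{1-|\zeta_j(p)|}\le\frac{|S_j|}{2\dist(p,S_j)} .
\end{equation}
Let $\cX_j$ be the real Banach space of functions $G$ which are holomorphic
outside $S_j$, vanish at infinity and have finite norm $\|G\|:=\sup|\Im G|$. Every
bounded real function on $O_j$ is, in a unique way, a constant plus $\Im G$ with
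$G\in\cX_j$. The Taylor coefficients of $G$ in the variable $\zeta_j$ are at most
$2\|G\|$, so that $|G(p)|\le\|G\|\,|S_j|/\dist(p,S_j)$.

Put $\mu_j:=|S_j||j|^\tau$. Let $\cX$ be the space of sequences $\bG=(G_j)$, with
$G_j\in\cX_j$, such that $\|\bG\|_\cX:=\sum_j\mu_j\|G_j\|<\infty$. We set
\[
\Sigma\bG:=\sum_j(G_j+G_j^*),
\]
and we denote by $\Sigma_i\bG$ the same series without the term $G_i$. By Theorem
\ref{thm:curve}$(iv)$, $|\Sigma_i\bG|\le C|i|^\tau\|\bG\|_\cX$ on $S_i$. We define
$c_i(\bG)\in\R$ and $(\cK\bG)_i\in\cX_i$ by
\begin{equation}\label{K}
\Im\Sigma_i\bG=c_i(\bG)+\Im(\cK\bG)_i\qquad\text{on }O_i .
\end{equation}
Then $|c_i(\bG)|+\|(\cK\bG)_i\|\le C|i|^\tau\|\bG\|_\cX$. Hence $\cK$ has norm at
most $C\Gamma_{2\tau}\le1/2$ on $\cX$, and $\mathrm I+\cK$ is invertible.

Run through $O_j$ so that $z$ increases along the edge on which $n=n_-$. Let
$\iota_j=1$ if $\arg\zeta_j$ increases in this direction, and $\iota_j=-1$
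otherwise. For $\phi=(\phi_j)\in\T^\cJ$ we set
\[
H_j(p,\phi_j):=-\iota_j\log\big(1-e^{\ii\iota_j\phi_j}\zeta_j(p)\big),\qquad
\bH(\phi):=\big(H_j(\cdot,\phi_j)\big)_{j\in\cJ}\in\cX,
\]
and we define
\begin{equation}\label{abeldef}
\bG(\phi):=(\mathrm I+\cK)^{-1}\bH(\phi),\qquad
\cA_i(\phi):=\phi_i-2c_i(\bG(\phi)),\qquad
T_l(\phi):=\big(\Sigma\bG(\phi)\big)(q_l).
\end{equation}
Below, $K_r$ denotes various constants with the dependence stated in Theorem
\ref{thm:abel}.

\begin{lem}\label{lem:A}
One has
\[
\cA_i(\phi)=\phi_i+\sum_jA_{ij}(\phi_j),\qquad T_l(\phi)=\sum_jT_{lj}(\phi_j),
\]
where $A_{ij},T_{lj}\in C^\infty(\T,\R)$ satisfy, for every $r\ge1$,
\[
\|A_{ij}\|_{C^r}\le K_r\,\mu_j|i|^{r\tau},\qquad \|T_{lj}\|_{C^r}\le K_r\,\mu_j .
\]
\end{lem}

\begin{proof}
Let $x$ be the left side of \eqref{zeta}. Expanding the logarithm, we see that the
$C^r$ norm of $H_j(p,\cdot)$ is at most $C_r\,x(1+x)^{r-1}$. If $p$ lies on a
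segment with index $i$ other than $S_j$, then $x\le C\mu_j|i|^\tau\le C|i|^\tau$,
and this norm is at most $C_r\mu_j|i|^{r\tau}$. At $p=q_l$ it is at most
$C_r\mu_j$.

Let $\bH_j$ be the sequence whose only nonzero entry is $H_j$. As functions of
$\phi_j$, the number $c_i(\bH_j)$ and the vector $\cK\bH_j\in\cX$ have $C^r$ norms
at most $C_r\mu_j|i|^{r\tau}$ and $C_r\mu_j\Gamma_{(r+1)\tau}$ respectively. The
lemma now follows from
\[
\bG(\phi)=\sum_j\big(\bH_j-(\mathrm I+\cK)^{-1}\cK\bH_j\big).\qedhere
\]
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:abel}$(i)$}]
For $\alpha\in\R^\cJ$ the equation $\cA(\phi)=\alpha$ reads
\begin{equation}\label{fixed}
\phi_i=\alpha_i-\sum_jA_{ij}(\phi_j).
\end{equation}
Every solution satisfies $\sup_i|i|^{-\tau}|\phi_i-\alpha_i|<\infty$. In this
weighted norm the right side has Lipschitz constant at most
$C\Gamma_{2\tau}\le1/2$. Thus $\cA$ is a bijection of $\R^\cJ$. It commutes with
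the translations by $2\pi\Z^\cJ$, so it induces a continuous bijection of the
compact space $\T^\cJ$, that is, a homeomorphism.

Now replace $\alpha$ by $\alpha+\mathbf k\theta$. We claim that every derivative
of order $r\ge1$ of the solution satisfies
\begin{equation}\label{phider}
|\partial_\theta^r\phi_i|\le K_r|i|^{r\tau}.
\end{equation}
It is enough to prove this when the sum in \eqref{fixed} is restricted to a finite
set, with constants independent of that set. Indeed the solutions of the truncated
equations are smooth by the implicit function theorem, and they converge to $\phi$
in the weighted norm, uniformly in $\theta$. Assume \eqref{phider} for the orders
less than $r$, and differentiate \eqref{fixed} $r$ times. By Lemma \ref{lem:A},
and since $|k_i|\le|i|^\tau$,
\[
|\partial_\theta^r\phi_i|\le C|i|^\tau\sum_j\mu_j|\partial_\theta^r\phi_j|
+K_r|i|^{r\tau}.
\]
Multiply by $\mu_i$ and sum. Since $C\Gamma_{2\tau}\le1/2$, we get
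$\sum_j\mu_j|\partial_\theta^r\phi_j|\le K_r$, and \eqref{phider} follows.
Consequently $\|T_{lj}(\phi_j)\|_r\le K_r\mu_j|j|^{r\tau}$. Summing over $j$ gives
\eqref{Tsmooth}.
\end{proof}

\subsection{The divisor of a Lax family}

Let $L(t)$ be a Lax family with $L(0)=L$.

\begin{lem}\label{lem:cons}
For non-real $\lambda$ one has $\partial_tm_l=\partial\beta_l$. The exponents
$p_l$, the functions $W,\ell,\rho$, the gaps and the segments do not depend on $t$.
\end{lem}

\begin{proof}
On a line, extend the solution $\psi_l$ of $L(0)\psi=\lambda\psi$ to a joint
solution of $L\psi=\lambda\psi$ and $\psi_t=B\psi$. The vector
$(\psi,\psi',\psi'')$ solves a linear ODE in $t$ whose coefficients are bounded
uniformly in $x$. Hence its exponential rates at $x=\pm\infty$ do not change, and
it is the $l$-th Floquet solution of $L(t)$ for every $t$. This gives
$\partial_tm_l=\partial\beta_l$. Averaging, we see that $p_l$ is constant. The
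exponents determine $W$, hence $\rho$ by Lemma \ref{lem:rot}, and hence the
hyperbolic set. The ODE in $t$ also preserves the three Lyapunov exponents of
$L\psi=\lambda\psi$ for real $\lambda\ne0$, and therefore it preserves $\ell$.
\end{proof}

We treat space and time together. Let $D$ be $\partial$ or $\partial_t$, and let
$\beta_D:=D\psi/\psi$. Thus $\beta_D$ equals $m_l$ or $\beta_l$ on the $l$-th
sheet. We define the real rational functions
\[
R_\partial(p):=p,\qquad
R_{\partial_t}(p):=cp^2+\sum_{l=1}^3\frac{e_l\,\dot p_l(0)}{p-q_l},
\]
where $\dot p_l(0)$ is the derivative in $\lambda$. It is nonzero because $p$ is
injective. For $\chi\in C_c^\infty(\T^\nu\times\cI,\R)$ we denote by
$(\chi,\cdot)$ the pairing with distributions, and we set
\begin{equation}\label{Fdef}
F:=\big(\chi,\ \beta_D-R_D(p)\big).
\end{equation}
The function $\beta_D$ has poles on the ovals. Testing against $\chi$ removes
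them, as the next lemma shows.

\begin{lem}\label{lem:Freg}
The function $F$ is regular. The polynomial $P$ in \eqref{cauchy} is constant, and
it vanishes if $D=\partial$.
\end{lem}

\begin{proof}
By the choice of $R_D$, the function $F$ is holomorphic near $\lambda=0$ on each
sheet. Since $p$ is injective and open, it stays away from the points $q_l$ when
$\lambda$ stays away from $0$. There $R_D(p)$ is polynomially bounded. Property (b),
the symmetry in (a) and the bound on the branch $m_0$ are now clear.

On the branch $f+n$ we have $\psi'/\psi=f+n$ and $\psi''/\psi=f'+f^2+Q+2fn$. Using
the Riccati equation and Lemma \ref{lem:cons}, we can write
\[
\beta_D=a_0+a_1n,\qquad Dn=a_2+a_3n-a_1n^2 .
\]
Away from $\lambda=0$ the coefficients $a_0,\dots,a_3$ are smooth in $(\theta,t)$,
holomorphic in $z$, real for real $z$, and polynomially bounded in $z$ on the
support of $\chi$. It follows that
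\begin{equation}\label{Theta}
(\chi,\beta_D)=(\chi,\Theta)+\big(D\chi,\log(n+\ii)\big),\qquad
\Theta:=\beta_D+\frac{Dn}{n+\ii}=a_0+\frac{a_2+(a_3+\ii a_1)n}{n+\ii}.
\end{equation}
Since $\Im n>0$, the function $\Theta$ is polynomially bounded in $z$. By Lemma
\ref{lem:tail}, so is the $L^2(\T^\nu)$ norm of $\log(n+\ii)$. This proves (a).

By Lemmata \ref{lem:H1} and \ref{lem:cons}, almost every $z$ outside the
hyperbolic set satisfies the hypotheses of Lemma \ref{lem:kotani} for all $t$. For
such $z$ we have $n(z+\ii\eta)-n(z-\ii\eta)\to0$ in measure. Both $\Theta$ and
$\log(n+\ii)$ are Lipschitz functions of $n$ in the upper half-plane, and they are
bounded in $L^2$. Together with \eqref{pboundary} this gives (c).

Finally let $p\to+\infty$ along the real axis, hence on the branch $m_0$. Lemma
\ref{lem:pert} gives $m_0=p+O(1/p)$ and $m_0'=O(1)$. Hence $F$ is bounded, and it
tends to $0$ if $D=\partial$. The series in \eqref{cauchy} tends to $0$ by Theorem
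\ref{thm:curve}$(iv)$. The statement on $P$ follows.
\end{proof}

\begin{lem}[{\bf Divisor}]\label{lem:div}
For each $j\in\cJ$ there is a continuous function
$\phi_j\colon\T^\nu\times\cI\to\T$ such that, for both choices of $D$ and every
$\chi$,
\begin{equation}\label{imbeta}
\Im(\chi,\beta_D)=\tfrac12(\chi,D\phi_j)+\Im\big(\chi,DH_j(p,\phi_j)\big)
\qquad\text{almost everywhere on }O_j .
\end{equation}
Here $D\phi_j$ is the distribution defined by the local lifts of $\phi_j$.
\end{lem}

\begin{proof}
On $O_j$ we have $n=\cot\vartheta$, where $\vartheta$ is the Pr\"ufer angle of
$y_+$ on one edge and of $y_-$ on the other. By Lemma \ref{lem:tail} we can pass
to the limit in \eqref{Theta}. In the limit
\[
\Im\Theta=-\frac{Dn}{1+n^2}=D\vartheta,\qquad
\arg(n+\ii)=\vartheta-\pi\lfloor\vartheta/\pi\rfloor .
\]
Therefore
\begin{equation}\label{floor}
\Im(\chi,\beta_D)=\pi\big(\chi,D\lfloor\vartheta/\pi\rfloor\big).
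\end{equation}

Choose continuous determinations of $\vartheta_\pm$ on
$\R^\nu\times\cI\times I_j$ with $\vartheta_-<\vartheta_+<\vartheta_-+\pi$. By
\eqref{mono} and \eqref{Qmono}, $\vartheta_-$ is strictly increasing in $z$ and
$\vartheta_+$ is strictly decreasing. Parametrize the universal cover of $O_j$ by
$\zeta_j=e^{\ii\iota_j\xi}$, $\xi\in\R$. On the successive edges take
$\vartheta=\vartheta_-$, $\vartheta_+$, $\vartheta_-+\pi$, and so on. Then
$\vartheta(\theta,t,\xi)$ is defined for $\xi$ outside a fixed discrete set, it is
continuous in $(\theta,t)$ and strictly increasing in $\xi$, and it increases by
$\pi$ over a period. Possible jumps at the endpoints of the gap play no role.
Define
\[
\phi_j(\theta,t):=-\inf\{\xi:\ \vartheta(\theta,t,\xi)\ge0\}.
\]
This function is continuous, by strict monotonicity. A translation of $\theta$ by
an element of $2\pi\Z^\nu$ changes $\vartheta$ by a constant multiple of $\pi$, so
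$\phi_j$ is well defined modulo $2\pi$ on $\T^\nu\times\cI$. For all $\xi$ outside
a discrete set,
\[
\pi\Big\lfloor\frac\vartheta\pi\Big\rfloor
=\pi\Big\lfloor\frac{\phi_j+\xi}{2\pi}\Big\rfloor
=\frac{\phi_j+\xi-\pi}2-\Im\log\big(1-e^{\ii(\phi_j+\xi)}\big)
=\frac{\phi_j+\xi-\pi}2+\Im H_j(p,\phi_j).
\]
Inserting this in \eqref{floor} we obtain \eqref{imbeta}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:abel}$(ii)$}

Let $\phi=(\phi_j)$ be given by Lemma \ref{lem:div}. Let $F$ be as in
\eqref{Fdef}, and let $\bF=(F_j)$ be the sequence of Cauchy integrals in
Proposition \ref{prop:cauchy}.

We first check that $\bF\in\cX$. In the variable $\zeta_i$, the function $F_i$ is
the Riesz projection of a bounded odd function on the circle, namely of its jump.
Hence it belongs to the Hardy space $H^2$. By \eqref{cauchy} and Lemma
\ref{lem:Freg},
\begin{equation}\label{bdry}
\Im F=\Im F_i+\Im\Sigma_i\bF\qquad\text{almost everywhere on }O_i .
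\end{equation}
Both $F$ and $\Sigma_i\bF$ are bounded on $O_i$ by a polynomial in $|i|$; for the
second function this follows from Theorem \ref{thm:curve}$(iii)$ and $(iv)$. Thus
$F_i\in\cX_i$, with polynomially bounded norm, and $\bF\in\cX$.

On $O_i$ write $\Im R_D=r_i+\Im R_i$, with $r_i\in\R$ and $R_i\in\cX_i$. Then
$\bR:=(R_i)\in\cX$. We insert \eqref{imbeta} and \eqref{K} in \eqref{bdry}, and
separate the constants from the elements of $\cX_i$. With $\bar\chi:=(\chi,1)$ we
obtain
\begin{equation}\label{split}
(\mathrm I+\cK)\bF=\big(\chi,D\bH(\phi)\big)-\bar\chi\,\bR,\qquad
c_i(\bF)=\tfrac12(\chi,D\phi_i)-\bar\chi\,r_i .
\end{equation}
The pairing with $D\bH(\phi)$ is taken pointwise in $p$. The operator $\cK$, the
functionals $c_i$ and the evaluation of $\Sigma$ at $q_l$ only involve values of
$H_j$ at positive distance from $S_j$, where $H_j$ is smooth in $\phi_j$. Hence
they commute with this pairing, and so does
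$(\mathrm I+\cK)^{-1}=\mathrm I-(\mathrm I+\cK)^{-1}\cK$. Setting
$\widetilde\bR:=(\mathrm I+\cK)^{-1}\bR$, the first equation in \eqref{split}
gives
\begin{equation}\label{Fsol}
\bF=\big(\chi,D\bG(\phi)\big)-\bar\chi\,\widetilde\bR .
\end{equation}
Since $\chi$ is arbitrary, the second equation in \eqref{split} and
\eqref{abeldef} now give
\[
D\,\cA_i(\phi)=2r_i-2c_i(\widetilde\bR)
\]
in the sense of distributions. For $D=\partial$ we have $\bR=0$ and
$2r_i=\omega\cdot k_i$. For $D=\partial_t$ the right side is a constant, which we
call $\Omega_i$. The continuous $\T$-valued function
$\cA_i(\phi)-k_i\cdot\theta-\Omega_it$ is then constant in $t$ and along the dense
lines $\theta+\omega x$. This proves \eqref{linear}.

Finally we evaluate \eqref{cauchy} at $p=q_l$, where both sides are holomorphic.
By \eqref{Fsol},
\[
F(q_l)=P+\big(\chi,DT_l(\phi)\big)-\bar\chi\,(\Sigma\widetilde\bR)(q_l).
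\]
For $D=\partial$ we have $P=0$ and $\widetilde\bR=0$, and this is the first
identity in \eqref{trace2}. For $D=\partial_t$, the value $F(q_l)$ differs from
$(\chi,\beta_l^0)$ by a constant multiple of $\bar\chi$. Subtracting the
identities for $l=1$ and $l=3$ eliminates $P$ and gives the second identity in
\eqref{trace2}. \qed

\section{Global existence and conclusions}\label{sec:concl}

\begin{proof}[{\bf Proof of Theorem \ref{thm:lin}}]
By Theorem \ref{thm:curve} we can choose $s$ and $\e$ so that
$\Gamma_{(r+4)\tau}$ is as small as we wish for the operator $L(0)$. With the
notation of Theorem \ref{thm:abel}, set
\[
\cT_l(\alpha)(\theta):=T_l\big(\cA^{-1}(\alpha^0+\alpha+\mathbf k\theta)\big).
\]
This function is jointly continuous on $\T^\cJ\times\T^\nu$. By \eqref{Tsmooth},
$\cT_l(\alpha)$ is bounded in every $C^{r'}$ norm and small in $C^{r+3}$,
uniformly in $\alpha$. By interpolation $\cT_l$ is continuous with values in
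$C^\infty(\T^\nu)$. Item $(i)$ follows from \eqref{linear} and \eqref{trace2}.

At $\lambda=0$ equation \eqref{ricc} gives
\[
am_l+b=-(m_l''+3m_lm_l'+m_l^3),\qquad l=1,3 .
\]
This is a linear system for $(a,b)$, and for $(m_1,m_3)=(\sqrt3,-\sqrt3)$ its
solution is $(-3,0)$. Take $m_l=q_l+\partial\cT_l(\alpha)$ and recall \eqref{q}.
Then the solution is a continuous function of $\alpha$ with values in $C^\infty$,
and it is close to $(-3,0)$ in $C^r$. This proves $(ii)$.
\end{proof}

In the next two proofs we apply Theorem \ref{thm:lin} with a scalar multiple of
$\omega$. It satisfies \eqref{dioph} with $\gamma$ replaced by $\gamma/4$.

\begin{proof}[{\bf Proof of Theorem \ref{thmB}}]
Let $\Lambda:=(1-\partial_x^2)^{1/2}$. In the variables
$u_\pm=u\pm\Lambda^{-1}v$ the system \eqref{Bsq} reads
\[
\partial_tu_\pm=\pm\partial_x\Lambda u_\pm\mp\partial_x\Lambda^{-1}(u^2).
\]
On each space $H^s(\T^\nu)$ the operator $\partial_x\Lambda$ generates a unitary
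group and $\partial_x\Lambda^{-1}$ is bounded. Hence smooth data give a unique
smooth local solution, which can be continued as long as $\|u\|_0$ stays bounded.

Set $\partial:=\sqrt{12}\,\partial_x$ and
\[
a:=-3+6u,\qquad b:=\tfrac12\partial a+6v,\qquad
B:=\tfrac1{\sqrt{48}}\big(\partial^2+\tfrac23a\big).
\]
A direct computation gives
\[
[\partial^2+\tfrac23a,\,L]=(2b'-a'')\,\partial+b''-\tfrac23a'''-\tfrac23aa',
\]
and it follows that $L_t=[B,L]$ is equivalent to \eqref{Bsq}. Let $\cI$ be the
largest open interval containing $0$ on which the solution exists and
$|L(t)|<\delta_0$. On $\cI$ we have a Lax family with $B_0=0$. We apply Theorem
\ref{thm:lin}$(ii)$ with $r=1$ and $\delta$ small. It shows that
$|L(t)|\le\delta_0/2$ on $\cI$, so $\cI=\R$ by the continuation criterion. The
same item shows that $(u,v)$ is almost periodic.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thmDP}}]
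Equation \eqref{DP} is equivalent to
$U_t+UU_x+\frac32\partial_x\Lambda^{-2}(U^2)=0$. The standard energy method on
$\T^\nu$ gives a unique smooth local solution, which can be continued as long as
$\|U\|_1$ stays bounded. By \eqref{DP}, $M$ remains positive.

\smallskip\noindent
\emph{Straightening.} We carry out on the torus the reciprocal transformation of
\cite{DHH}. The function $g:=M^{1/3}/\sqrt3$ satisfies $g_t+(Ug)_x=0$, so
$\bar g:=\av g$ is constant. By \eqref{dioph} there is a smooth function $Y$ with
\[
Y_x=g-\bar g,\qquad Y_t=-Ug,\qquad \av{Y(\cdot,0)}=0 .
\]
Put $\tilde\omega:=\omega/\bar g$ and
$\tilde\theta=\Xi_t(\theta):=\theta+\tilde\omega\,Y(\theta,t)$. The map $\Xi_t$ is
homotopic to the identity and has Jacobian $g/\bar g>0$, so it is a diffeomorphism
of $\T^\nu$. From now on we use the variables $(\tilde\theta,t)$, and
$\partial:=\tilde\omega\cdot\partial_{\tilde\theta}$. In these variables
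$\partial_x=g\,\partial$, while the vector field $\partial_t+U\partial_x$ becomes
$\partial_t$.

\smallskip\noindent
\emph{The Lax family.} By \cite{DHH}, in the original variables \eqref{DP} is the
compatibility condition of
\[
\Psi_{xxx}-\Psi_x=\lambda g^3\Psi,\qquad
\Psi_t=3^{3/2}\lambda^{-1}\Psi_{xx}-U\Psi_x+U_x\Psi .
\]
For $\psi=g\Psi$ these equations become $L\psi=\lambda\psi$ and
$\psi_t=\lambda^{-1}B_0\psi$, where
\[
L=\partial^3+a\,\partial+\tfrac12a',\qquad a=\frac{g'^2-2gg''-1}{g^2},\qquad
B_0=3^{3/2}\,g\circ(g\partial)^2\circ g^{-1}.
\]
At $\lambda=0$ the Floquet solutions correspond to $\Psi=e^x,1,e^{-x}$. Hence
Definition \ref{def:lax}(ii) holds with $e_1=e_3=3^{3/2}$ and $e_2=0$, and
$m_1-m_3=2/g$ at $\lambda=0$.

For $l=1,3$ and small $\lambda$ write $\Psi_{xx}/\Psi=1+\lambda w$. The spectral
equation gives $w_x+w\,\Psi_x/\Psi=g^3$. At $\lambda=0$ this reads
$w_x\pm w=3^{-3/2}M$, whose only bounded solution is $w=3^{-3/2}(\pm U-U_x)$.
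Therefore $\beta_1^0-\beta_3^0=2U$.

\smallskip\noindent
\emph{Reconstruction.} If $U_0-1$ is small in a sufficiently high fixed norm, then
$L(0)$ satisfies the hypothesis of Theorem \ref{thm:lin} with $r=1$ and $\delta$
small. Let $\cI$ be the largest open interval containing $0$ on which the solution
exists and $|L(t)|<\delta_0$. With $X:=\frac12(\cT_1-\cT_3)$, formula
\eqref{trace} becomes
\[
\frac1g=\frac{q_1-q_3}2+\partial X(\Omega t),\qquad
U=\frac E2+\partial_t\big[X(\Omega t)\big].
\]
On the other hand $\partial(-Y/\bar g)=1/g-1/\bar g$ and
$\partial_t(-Y/\bar g)=U$. Averaging in $\tilde\theta$ gives
$(q_1-q_3)/2=1/\bar g$, and then $-Y/\bar g=X(\Omega t)+Et/2+x_0$ for a constant
$x_0$. Consequently
\[
\Xi_t^{-1}=\mathrm{id}+\omega\,\big(X(\Omega t)+Et/2+x_0\big).
\]
Since $\|X(\alpha)\|_1\le\delta$, the formula
\[
\mathcal G(\alpha):=\big(1/\bar g+\partial X(\alpha)\big)^{-1}\circ
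\big(\mathrm{id}+\omega X(\alpha)\big)^{-1}
\]
defines a continuous map from $\T^\cJ$ to $C^\infty(\T^\nu)$. Here the first
factor is a reciprocal and the second is an inverse diffeomorphism. In the
original variables we have
\[
g(\theta,t)=\mathcal G(\Omega t)\big(\theta-\omega(Et/2+x_0)\big),\qquad
U=3^{3/2}\Lambda^{-2}(g^3).
\]
Thus $U$ is the restriction to $\cI$ of an almost periodic map, with frequencies
$(\Omega,E\omega/2)$. In particular $\|U\|_1$ is bounded on $\cI$. Moreover
$|L(t)|\le\delta_0/2$ by Theorem \ref{thm:lin}$(ii)$. Hence $\cI=\R$, and the
proof is complete.
\end{proof}

\appendix

\section{A KAM estimate for the gaps}\label{app}

The following proposition is a variant of known results. The scheme is that of
Moser and P\"oschel \cite{MP} and Eliasson \cite{El}, and gap estimates of this
type are proved in \cite{HA}, \cite{LYZZ}, \cite{CW}. We include the proof because
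we need uniformity in the energy, together with decay of every order under one
smallness condition.

\begin{prop}\label{prop:kam}
For every $r\ge0$ and $\delta>0$ there exist $s=s(r,\nu,\tau)$ and $\e>0$ such
that the following holds. Let $Q=V-E$, where $V\in C^\infty(\T^\nu,\R)$,
$\|V\|_s\le\e$ and $E\ge-3$. If $\ell(Q)>0$, then $Q$ is hyperbolic. If moreover
$2\rho(Q)=\omega\cdot k$ with $k\ne0$, then
\[
\ell(Q)\le\delta|k|^{-r},\qquad
\ell(Q)\le C_{r'}|k|^{-r'}\quad\text{for every }r' .
\]
The constant $C_{r'}$ does not depend on $E$, and depends on $V$ only through an
upper bound for one of its $C^{s'}$ norms.
\end{prop}

\begin{proof}
We use the norms $|F|_s:=\sum_k\|\hat F_k\|(1+|k|)^s$. With
$\kappa:=\max(1,E)^{1/2}$, the vector $(\kappa y,y')$ solves a linear system with
matrix $A_0+F_0(\theta)\in\mathfrak{sl}(2,\R)$, where $A_0$ is constant,
$\|A_0+A_0^T\|\le4$ and $|F_0|_s\le|V|_s\le C_s\|V\|_{s+\nu+1}$.

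Let $A\in\mathfrak{sl}(2,\R)$ satisfy $\|A+A^T\|\le5$, and let $\pm\ii\alpha$ be
its eigenvalues, with $\alpha$ real or imaginary. Then $A$ is unitarily equivalent
to a triangular matrix whose off-diagonal entry is at most $5$ in modulus. If
$\alpha\ne0$, it is conjugate to its real normal form by a matrix in $SL(2,\R)$ of
squared norm at most $C(1+|\alpha|^{-1})$.

\smallskip\noindent
\emph{The step.} Let $N_{n+1}:=N_n^{3/2}$, with $N_0$ large. Given $A_n+F_n$, with
$A_n$ as above, put $N:=N_n$ and $d:=\frac\gamma2(2N)^{-\tau}$.

If $|2\alpha-\omega\cdot k|\ge d$ for $0<|k|\le N$, we set $k_n:=0$, $N':=N$,
$\tilde A:=A_n$ and $\tilde F:=F_n$. Otherwise $\alpha$ is real and
$|\alpha|\ge d/2$. We choose its sign so that the normal form of $A_n$ is
$\alpha J$, where $J$ generates the rotations, and we choose $0<|k_n|\le N$ with
$|2\alpha-\omega\cdot k_n|<d$. We conjugate $A_n$ to $\alpha J$ and then apply the
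rotation $\exp(\frac12k_n\cdot\theta\,J)$. The new matrix is $\tilde A+\tilde F$,
with $\tilde A=(\alpha-\frac12\omega\cdot k_n)J$. The rotation shifts the Fourier
modes of the perturbation by $0$ or $\pm k_n$. In this case we set $N':=2N$.

Let $\Pi$ be the projection on the modes $0<|k|\le N'$, and $\Pi^\perp$ the
projection on the modes $|k|>N'$. In both cases
\[
|\tilde F|_0\le CN^\tau|F_n|_0,\qquad
|\tilde F|_s\le C_sN^\tau(|F_n|_s+N^s|F_n|_0),\qquad
|\Pi^\perp\tilde F|_0\le CN^{\tau-s}|F_n|_s .
\]
For $0<|k|\le N'$ the eigenvalues of
$\ii\omega\cdot k-\operatorname{ad}\tilde A$ have modulus at least $d$. By the
triangular form, the inverse of this operator has norm at most $CN^{3\tau}$. We
solve $Y'-[\tilde A,Y]=\Pi\tilde F$ and conjugate by $e^Y$. The new matrix is
\[
\tilde A+e^{-Y}\tilde Fe^{Y}-\int_0^1e^{-tY}(\Pi\tilde F)e^{tY}\,dt
=:A_{n+1}+F_{n+1},\qquad A_{n+1}:=\tilde A+\av{\tilde F}.
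\]
Set $\e_{n,s}:=|F_n|_s$ and $\mathtt a:=5\tau+1$. As long as
$N_n^{\mathtt a}\e_{n,0}\le1$, we get for every $s\ge0$
\begin{equation}\label{iter}
\e_{n+1,0}\le N_n^{\mathtt a}\big(\e_{n,0}^2+N_n^{-s}\e_{n,s}\big),\qquad
\e_{n+1,s}\le C_sN_n^{\mathtt a}\big(\e_{n,s}+N_n^s\big),
\end{equation}
and $\|A_{n+1}+A_{n+1}^T\|\le\|A_n+A_n^T\|+N_n^{\mathtt a}\e_{n,0}$.

\smallskip\noindent
\emph{Convergence.} Fix an integer $M\ge2\mathtt a+2r+2$. If $N_0$ is large in
terms of $M$ and $\e_{0,8M}\le N_0^{-M}$, then \eqref{iter} with $s=8M$ gives by
induction
\[
\e_{n,0}\le N_n^{-M},\qquad \e_{n,8M}\le N_n^{6M},\qquad \|A_n+A_n^T\|\le5 .
\]
For any $s'\ge8(\mathtt a+1)$, the numbers $u_n:=\e_{n,s'}N_n^{-3s'/4}$ satisfy
$u_{n+1}\le C_{s'}N_n^{-1}(u_n+1)$, so they are bounded. Suppose that
$\e_{n,0}=O(N_n^{-M'})$ for some $M'\ge M$. The first inequality in \eqref{iter},
with $s=8M'$, gives
\[
\e_{n+1,0}=O(N_n^{\mathtt a-2M'})=O(N_{n+1}^{-M'-2/3}).
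\]
Hence $\e_{n,0}=O(N_n^{-M'})$ for every $M'$, with constants of the required type.

\smallskip\noindent
\emph{Conclusion.} All the conjugations preserve hyperbolicity and the Lyapunov
exponent. Only the rotations change the rotation number, by
$\pm\omega\cdot k_n/2$. Let $C_1$ be a large constant. For each $n$ there are two
possibilities.
\begin{itemize}
\item The matrix $A_n$ has real eigenvalues $\pm\mu$ with
$\mu>C_1\e_{n,0}^{1/2}$. After diagonalizing $A_n$, the perturbation is at most
$\mu/10$. By the invariant cone criterion the system is hyperbolic, with rotation
number zero. Thus $Q$ is hyperbolic and $2\rho(Q)=\omega\cdot k$, where
$|k|\le|k_0|+\dots+|k_{n-1}|$. This means $k=0$ if $n=0$, and $|k|\le2N_{n-1}$
otherwise.
\item The eigenvalues of $A_n$ have real parts at most $C_1\e_{n,0}^{1/2}$ in
modulus. We put $A_n$ in triangular form and rescale one coordinate by
$\e_{n,0}^{1/2}$. This gives $\ell(Q)\le C\e_{n,0}^{1/2}$.
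\end{itemize}
If $\ell(Q)>0$, the first possibility occurs for large $n$, so $Q$ is hyperbolic.
If $2\rho(Q)=\omega\cdot k$ with $k\ne0$, let $n$ be the least index with
$|k|\le2N_n$. For this $n$ the first possibility is excluded. Hence
$\ell(Q)\le C\e_{n,0}^{1/2}$, with $N_n\ge\max(N_0,|k|/2)$. This gives the second
estimate of the proposition. It also gives $\ell(Q)\le C\,2^rN_0^{-1}|k|^{-r}$,
which is the first estimate if $N_0$ is large.
\end{proof}

\end{document}
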